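\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Global regularity of 2D density patches\\enclosed by an elastic membrane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the immersed boundary problem with bending, in which a closed elastic curve separates two Navier-Stokes fluids in the plane. The question is whether large solutions can break down, either because the curve loses its smoothness or because it touches itself. We first prove that $C^{2+\gamma}$ regularity lasts as long as the curve is embedded. We then prove that self-contact does not occur. For stretching energies that penalize total compression, this yields a unique global strong solution for data of any size, with arbitrary jumps of density and viscosity and no damping in the membrane.
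\end{abstract}

\section{Introduction}

Let two incompressible fluids fill $\R^2$, separated by a closed curve $\Gamma(t)=X(\T,t)$ that moves with them,
\begin{equation}\label{kin}
\nabla\cdot u=0,\qquad X_t(s,t)=u(X(s,t),t),
\end{equation}
and that enters the Navier-Stokes equations through an elastic force,
\begin{equation}\label{NS}
\rho(u_t+u\cdot\nabla u)=\nabla\cdot(2\mu\D u)-\nabla p+\int_\T F(s,t)\,\delta(x-X(s,t))\,ds.
\end{equation}
Here $\D u$ is the symmetric gradient. The density and viscosity $(\rho,\mu)$ equal positive constants $(\rho_1,\mu_1)$ in the domain $D(t)$ enclosed by $\Gamma(t)$, and $(\rho_2,\mu_2)$ outside. The membrane has no mass, and it resists bending and stretching:
\begin{equation}\label{force}
F=-\E'(X)=-X_{ssss}+\Big(W'(|X_s|)\frac{X_s}{|X_s|}\Big)_s,\qquad \E(X)=\int_\T\Big(\frac12|X_{ss}|^2+W(|X_s|)\Big)ds,
\end{equation}
where $W\geq0$ is smooth on $(0,\infty)$. Energies of this form are standard in the immersed boundary method \cite{PESKIN}, \cite{ZHU}. We say that $W$ \emph{penalizes total compression} if, for some $c>0$,
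\begin{equation}\label{barrier}
W(r)\geq c\,r^{-2}\quad\text{for all small }r>0.
\end{equation}

When $F=0$ and $\mu_1=\mu_2$ one recovers the density patch problem of Lions \cite{LIONS}. Global regularity for any density jump is due to Liao and Zhang \cite{LZ} and, down to $C^{1+\gamma}$ boundaries, to Gancedo and Garc\'ia-Ju\'arez \cite{GG}. See \cite{SV} for recent work at critical regularity, and \cite{GG2}, \cite{LZI} for viscosity jumps under smallness conditions. In \cite{LZ} and \cite{GG} the velocity is Lipschitz regardless of the shape of the patch, so the boundary cannot touch itself. An elastic force destroys this a priori bound.

For immersed curves, the global results that we know of restrict the data. The Peskin problem (Stokes flow, no bending) is globally well-posed near circles \cite{LT}, \cite{MRS}, \cite{GMS} and under a geometric condition of medium size \cite{TW}. Its Navier-Stokes version is treated near equilibrium in \cite{TW2}. For Stokes flow with bending there is global existence near equilibrium \cite{LI}, and local well-posedness for inextensible curves \cite{GKM}.

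For thin structures coupled to Navier-Stokes, strong solutions exist for short times \cite{CCS}, and large weak solutions exist until the geometry degenerates, for instance by self-contact \cite{LR}, \cite{KSS}. Deciding whether contact happens is the main question left by these theorems. It does happen for a free surface facing vacuum \cite{SPLASH}. Between two inviscid fluids it is excluded if the solution is assumed to stay smooth \cite{FIL}.

The closest earlier result is that of Grandmont and Hillairet \cite{GH}. They exclude contact, and obtain global strong solutions, for a \emph{damped} beam that moves \emph{vertically}, as a graph over a \emph{flat wall}. Without damping, strong solutions of that model are known up to the first contact \cite{SS}, and weak solutions are known in a sense that allows contact \cite{CGH}.

Here we settle the large-data problem for \eqref{kin}-\eqref{barrier}: \emph{all compatible initial data launch a unique global strong solution, whose interface is an embedded $C^{2+\gamma}$ curve at all times} (Theorem \ref{main}). If \eqref{barrier} is dropped, the only possible breakdown is $\inf|X_s|=0$. The membrane is undamped, it moves in both directions, and it may fold into any number of layers. To our knowledge this is the first global regularity theorem without size restrictions for a freely moving elastic interface in a Navier-Stokes fluid. We do not treat membranes with mass, without bending, or exactly inextensible.

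The first half of the proof adapts the scheme of \cite{GG}, which builds on \cite{HOFF}, \cite{LZ}. One estimates a time derivative that follows the interface, so that the jumps of the coefficients are never differentiated. One then reads the momentum equation as a steady Stokes system with source $\rho D_tu$, and climbs from a rough interface to a regular one. In our case the rough level is $X\in H^2$, given by the energy, and a logarithmic multiplier bound closes the estimate at that level. We carry it out on a Galerkin system, as is done for beams in \cite{SS}.

The second half rules out contact. We test \eqref{NS} with a field that is essentially $X_{ss}$ on the curve and has a lubrication profile between nearby arcs. This bounds $\int h^{-1}$ for each gap $h$. That quantity is the thin film entropy of \cite{BF}, and its use through a cubic test profile comes from \cite{GH}. The new difficulties are that both sides of a gap bend, stretch and slide, that many gaps may close at once, and that no damping controls $X_{ts}$. We handle them with a weight that cancels the stretching of both sides, a preliminary bound on $\int\log h$ that allows localization, and a smoothing extension that makes inertia harmless.

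The paper is organized as follows. Section 2 fixes notation and two tools. Section 3 defines strong solutions and checks their physical properties. Section 4 propagates regularity while the curve is embedded, and Section 5 excludes self-contact. Section 6 combines both results.

\section{Notation}

We write $\T=\R/2\pi\mathbb{Z}$, $D_t=\partial_t+u\cdot\nabla$, $(p_1,p_2)^\perp=(-p_2,p_1)$, and $\|\cdot\|_p$ for the $L^p$ norm. An \emph{embedding} is an injective $X\in C^1(\T;\R^2)$ with $X_s\neq0$, oriented counterclockwise. It encloses the area $\cA(X)=\frac12\int_\T\det(X,X_s)\,ds$, which is a bounded quadratic form on $H^{1/2}(\T)$.

By duality, $H^{1/2}(\T)$ and $H^{-1/2}(\T)$ have the same space $\mathcal{M}$ of pointwise multipliers. It contains $H^1(\T)$, and we have the following variant of the inequality in \cite{BG}:
\begin{equation}\label{log}
\|g\|_{\mathcal M}\lesssim 1+\|g\|_{H^{1/2}}\log^{1/2}(2+\|g\|_{H^2}).
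\end{equation}
To see it, let $n=2+\|g\|_{H^2}$. The part of $g$ with frequencies above $n$ is $O(1)$ in $H^1$. Call $g_0$ the rest, and split $f\in H^{1/2}$ as $f_0+f_1$ at frequency $8n$. Then
$$\|g_0f_0\|_{H^{1/2}}\lesssim\|g_0\|_\infty\|f\|_{H^{1/2}}+\|g\|_{H^{1/2}}\|f_0\|_\infty,\qquad \|g_0f_1\|_{H^{1/2}}\lesssim\|g_0\|_\infty\|f\|_{H^{1/2}},$$
and the $L^\infty$ norms of $g_0,f_0$ are at most $C\log^{1/2}n$ times their $H^{1/2}$ norms.

Fix an even $\varphi\in C_c^\infty(-1,1)$ with integral one, and a cutoff $\eta$ with small support that equals one near $0$. For $g$ defined on $\T$ or $\R$ we set
$$Rg(s,r)=\eta(r)\int\varphi(\xi)g(s-r\xi)\,d\xi.$$
At $r=0$ the function $Ra+rRb$ has value $a$ and $r$-derivative $b$. Plancherel's theorem, interpolation and direct differentiation give, for $k\geq-1/2$,
\begin{equation}\label{ext}
\|Ra+rRb\|_{H^{k+1/2}}\lesssim\|a\|_{H^k}+\|b\|_{H^{k-1}},\qquad \|Ra+rRb\|_{W^{1,\infty}}\lesssim\|a\|_{W^{1,\infty}}+\|b\|_\infty.
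\end{equation}

\section{Strong solutions and physical conditions}

The functional $\E'(X)$ acts on $H^2(\T)$ when $X\in H^2$, and on $H^{1/2}(\T)$ when $X\in H^{7/2}$.

\begin{defi}\label{def}
A pair $(u,X)$ is a strong solution on $[0,T]$ if every $X(t)$ is an embedding, \eqref{kin} holds,
\begin{gather*}
X\in L^\infty(0,T;H^{7/2})\cap W^{1,\infty}(0,T;H^2),\qquad u\in L^\infty\big(0,T;H^1(\R^2)\cap H^2(\R^2\setminus\Gamma(t))\big),\\
D_tu\in L^\infty(0,T;L^2(\R^2))\cap L^2(0,T;H^1(\R^2)),
\end{gather*}
and, for a.e. $t$ and all divergence-free $\phi\in H^1(\R^2)$,
\begin{equation}\label{weak}
\int_{\R^2}\rho D_tu\cdot\phi+2\int_{\R^2}\mu\,\D u:\D\phi+\langle\E'(X),\phi\circ X\rangle=0.
\end{equation}
Data $(u_0,X_0)$ are compatible if $X_0\in H^{7/2}$ is an embedding, $u_0\in H^1(\R^2)\cap H^2(\R^2\setminus\Gamma_0)$ is divergence-free, $u_0\circ X_0\in H^2$, and the sum of the last two terms of \eqref{weak}, evaluated at the data, is $O(\|\phi\|_2)$.
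\end{defi}

A strong solution takes compatible values at almost every time. By interpolation it satisfies $X\in C([0,T];C^{2+\gamma})$ for all $\gamma\in(0,1)$.

\begin{prop}\label{basic}
Let $(u,X)$ be a strong solution and $E(t)=\frac12\|\sqrt\rho u\|_2^2+\E(X)$.
\begin{itemize}
\item[(i)] The stress $\mathcal T=2\mu\D u-pI$ satisfies $|X_s|(\mathcal T_2-\mathcal T_1)n=-F$ on $\Gamma(t)$, with $n$ the outer normal.
\item[(ii)] The area is constant, and $E(t)+2\int_0^t\|\sqrt\mu\,\D u\|_2^2=E(0)$.
\item[(iii)] Under \eqref{barrier}, $|X_s|$ has a positive lower bound that depends only on $W$ and $E(0)$.
\item[(iv)] If $|X_s|\geq c>0$, then $\|\phi\circ X\|_{H^{1/2}(\T)}\leq C(c,E(0))\|\phi\|_{H^1(\R^2)}$.
\end{itemize}
\end{prop}

Proof: De Rham's theorem provides the pressure, and (i) follows on integrating by parts in each phase. The area is constant because $\nabla\cdot u=0$. Since $D_t\rho=0$, the choice $\phi=u$ gives the energy balance.

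In particular $X_s$ is bounded in $H^1\subset C^{1/2}$. As in \cite{HK}, if $|X_s|$ has minimum $m$ at $s_0$, then $|X_s|\leq m+C|s-s_0|^{1/2}$. Hence $\int|X_s|^{-2}\gtrsim\log(1/m)$, which proves (iii).

For (iv), cover $\T$ by a bounded number of overlapping intervals on each of which $X$ is a bi-Lipschitz parametrization of a Lipschitz graph. Then apply the trace theorem on each graph. The distance between different arcs plays no role. \qed

\begin{rem}
Compatibility does not restrict the size of the data. For piecewise smooth data it amounts to the tangential part of (i), because the pressure absorbs the normal part. Given any smooth embedding and any smooth, compactly supported, divergence-free field, it is achieved by adding $1_{\{r>0\}}\nabla^\perp(\beta(s)r^2\eta(r/\eps))$ for a suitable $\beta$. Here $(s,r)$ are tubular coordinates, and the correction tends to zero in $H^1$ with $\eps$.
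\end{rem}

\section{Persistence of $C^{2+\gamma}$ regularity}

The point of the next theorem is that the lifespan does not depend on the higher norms of the data.

\begin{thm}\label{local}
Let $\bar X\in H^2$ be an embedding and $E_0>0$. There are $r_0,T_0>0$ such that all compatible data with
$$E(0)\leq E_0,\qquad \cA(X_0)=\cA(\bar X),\qquad\|X_0-\bar X\|_{C^1}<r_0$$
have a strong solution on $[0,T_0]$. Moreover, two strong solutions with the same data coincide.
\end{thm}

Proof: Until the end of Section \ref{acc}, implicit constants depend only on $\bar X$, $E_0$, $W$, $\rho_i$ and $\mu_i$. We consider curves with $\|X-\bar X\|_{C^1}\leq2r_0$, $\E(X)\leq E_0$ and $\cA(X)=\cA(\bar X)$, for $r_0$ small.

\subsection{Reduction to a fixed interface}

Near the unit circle we use the coordinates $(s,r)\mapsto(1-r)(\cos s,\sin s)$. Let $\tau_*,n_*$ be its unit tangent and inner normal, and $\tr$ the trace on it. If $\int g\cdot n_*=0$, we put $\cS g=\nabla^\perp(Ra+rRb)$, where $a$ is the mean-zero primitive of $g\cdot n_*$ and $b=-g\cdot\tau_*$. This field is divergence-free, it has trace $g$, and
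$$\|\cS g\|_2\lesssim\|g\|_{H^{-1/2}},\qquad\|\cS g\|_{H^1}\lesssim\|g\|_{H^{1/2}}.$$

Choose a smooth $N(s)$ with $\det(\bar X_s,N)>0$. The map $R\bar X+rN$ is a $C^1$ diffeomorphism on a thin collar of the circle, and it is smooth for $r\neq0$. By the smooth Schoenflies theorem, after shrinking the collar it extends to a $C^1$ diffeomorphism $\bar\Phi$ of $\R^2$ that is smooth off the circle and is the identity far away. Set
$$\Phi=\bar\Phi+R(X-\bar X),\qquad J=\det\nabla\Phi,\qquad A=J^{-1}\nabla\Phi.$$
By \eqref{ext}, $\Phi$ is uniformly bi-Lipschitz, $\tr\Phi=X$, and $\|\nabla^2\Phi\|_4\lesssim1$. Thus $A$ and $A^{-1}$ are multipliers of $H^1(\R^2)$. A field $u$ is divergence-free if and only if $A^{-1}(u\circ\Phi)$ is. On the circle,
$$A^{-1}\xi=L(X)\xi:=\det(\xi,N)\tau_*+\det(X_s,\xi)n_*.$$

Next we solve the area constraint. Let $\cQ$ be the kernel of $\cA'(\bar X)$ in $H^{1/2}$, and let $e$ be smooth with $\cA'(\bar X)e=1$. By the implicit function theorem our curves have the form
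$$X=\cX(q)=\bar X+q+c(q)e,\qquad q\in\cQ\cap H^2,$$
where the scalar function $c$ is smooth near $0\in\cQ$, with bounded derivatives up to order three. Here $q$ is the projection of $X-\bar X$ on $\cQ$ along $e$, and the same projection inverts $\cX'(q):\cQ\to\ker\cA'(X)$.

Let $V$ be the space of divergence-free $H^1$ fields that vanish on the circle, and let $K(q)=L(X)\cX'(q)$. Then
$$P(q)(g,w)=A\big(w+\cS K(q)g\big)$$
is an isomorphism, with uniform bounds, from $\cQ\times V$ onto the fields $\phi\circ\Phi$ with $\phi\in H^1$ divergence-free. Its trace is $\cX'(q)g$.

We look for $U=u\circ\Phi$ in the form $U=P(q)v$ with $v=(q_t,w)$, which encodes \eqref{kin}. The field $Y=U-\Phi_t$ vanishes on the circle, and
\begin{equation}\label{ALE}
(D_tu)\circ\Phi=U_t+\big((\nabla\Phi)^{-1}Y\big)\cdot\nabla U.
\end{equation}
Equation \eqref{weak} becomes
\begin{equation}\label{ref}
m(U_t,\phi)+b(Y,U,\phi)+a(U,\phi)+\langle\E'(X),\tr\phi\rangle=0
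\end{equation}
for $\phi=P(q)\tilde v$ with $\tilde v\in(\cQ\cap H^2)\times V$, where
\begin{gather*}
m(U,\phi)=\int\rho_*J\,U\cdot\phi,\qquad b(Y,U,\phi)=\int\rho_*\big((A^{-1}Y)\cdot\nabla U\big)\cdot\phi,\\
a(U,\phi)=2\int\mu_*J\operatorname{sym}\big(\nabla U(\nabla\Phi)^{-1}\big):\operatorname{sym}\big(\nabla\phi(\nabla\Phi)^{-1}\big).
\end{gather*}
The step functions $\rho_*=\rho\circ\Phi$ and $\mu_*=\mu\circ\Phi$ do not depend on time. By Korn's identity, $a(\phi,\phi)\gtrsim\|\nabla\phi\|_2^2$ on the range of $P(q)$.

\subsection{Approximate solutions}

Take increasing finite-dimensional spaces $\cQ_n\times V_n$ that contain $v(0)$ and have dense union in $(\cQ\cap H^2)\times V$. Imposing \eqref{ref} for $v,\tilde v\in\cQ_n\times V_n$ gives a smooth system of ordinary differential equations. We omit the index $n$.

We have $\tr Y=0$ and $\nabla\cdot(A^{-1}Y)=-J_t$. Therefore $b(Y,U,U)=\frac12m_t(U,U)$, where a subscript $t$ on a form means that its coefficients are differentiated. So the energy balance holds for the approximations. With $d=1+\|U\|_{H^1}$, it gives for $t\leq1$
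\begin{equation}\label{en}
\|U\|_2+\|X\|_{H^2}+\int_0^td^2\lesssim1.
\end{equation}
Hence $\|X(t)-X_0\|_{H^{1/2}}\lesssim t^{1/2}$, and by interpolation $\|X(t)-X_0\|_{C^1}\lesssim t^{1/12}$. The approximations thus exist and satisfy $\|X-\bar X\|_{C^1}<2r_0$ up to a time $T_0\leq1$ that depends only on $\bar X$ and $E_0$.

\subsection{Regularity of the acceleration}\label{acc}

Define
$$Z=P(q)v_t,\quad\Lambda=1+\|Z\|_2+\|X_t\|_{H^2},\quad z=\|Z\|_{H^1}+d\Lambda,\quad\lambda=d\log^{1/2}(2+\Lambda).$$
If $\phi=P(q)(g,w)$ with $(g,w)$ fixed, then
$$\phi_t=\cC\phi:=M\phi+A\cS(K'[q_t]g),\qquad M=A_tA^{-1}.$$
In particular $U_t=Z+\cC U$. The derivative of $K$ is
\begin{equation}\label{Kprime}
K'[g_1]g_2=\det(\partial_s\xi_1,\xi_2)n_*+c''[g_1,g_2]L(X)e,\qquad\xi_i=\cX'(q)g_i.
\end{equation}
Since $\Phi_t=RX_t$ and $X_t=\tr U$, we obtain from \eqref{ext}, the trace inequality and Ladyzhenskaya's inequality that
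$$\|\nabla\Phi_t\|_2\lesssim d,\qquad\|\nabla\Phi_t\|_\infty+\|\nabla^2\Phi_t\|_4\lesssim\Lambda,\qquad\|X_t\|_2+\|U\|_4+\|Y\|_4\lesssim d^{1/2}.$$
It follows that
\begin{equation}\label{C}
\|\cC\phi\|_{H^1}\lesssim\Lambda\|\phi\|_{H^1},\qquad\|U_t\|_{H^1}+\|X_{tt}\|_{H^{1/2}}+\|q_{tt}\|_{H^{1/2}}+\|M_t\|_2\lesssim z.
\end{equation}

Let $k=K'[q_t]q_t$ and $\tilde k=K'[q_t]q_{tt}$. As $L^{4/3}(\T)\subset H^{-1/2}$, interpolation gives
$$\|k\|_{H^{-1/2}}\lesssim\|X_t\|_2\|X_t\|_{H^{5/4}}+\|X_t\|_{H^{1/2}}^2\lesssim d\Lambda^{1/2}.$$
Thus $\|U_t\|_2\lesssim\Lambda+d\Lambda^{1/2}$, and \eqref{ref} with $\phi=U$ yields $d^2\lesssim\Lambda+d\Lambda^{1/2}$. We deduce that
\begin{equation}\label{L4}
d^2+\|U_t\|_2+\|\cS k\|_2\lesssim\Lambda,\qquad\|Z\|_4+\|U_t\|_4+\|Y_t\|_4+\|\cS k\|_4\lesssim(\Lambda z)^{1/2}.
\end{equation}
For $Y_t$ we used $\|\Phi_{tt}\|_4\lesssim\|\tr U_t\|_2$.

By \eqref{log}, $\|X_t\|_{\mathcal M}\lesssim\lambda$. So both $\det(\xi_s,X_t)$ and $\det(X_{ts},\xi)=\partial_s\det(X_t,\xi)-\det(X_t,\xi_s)$ are $O(\lambda\|\xi\|_{H^{1/2}})$ in $H^{-1/2}$. Moreover,
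$$k_t=\tilde k+K'[q_{tt}]q_t+K''[q_t,q_t]q_t,$$
and the last term is $O(d^3)=O(z)$ in $H^{-1/2}$. Therefore
\begin{equation}\label{k}
\|\cS\tilde k\|_2+\|\cS k_t\|_2\lesssim\lambda z,\qquad\|\cS\tilde k\|_4\lesssim(\lambda\Lambda)^{1/2}z.
\end{equation}

We now differentiate \eqref{ref} in time with $\tilde v$ fixed, and afterwards choose $\tilde v=v_t$. The result is
$$\frac12\frac{d}{dt}m(Z,Z)+a(Z,Z)+I_1+I_2+I_3+I_4=0,$$
where
\begin{align*}
I_1&=-\tfrac12m_t(Z,Z)+m_t(U_t,Z)+m((\cC U)_t,Z)+m(U_t,\cC Z),\\
I_2&=b_t(Y,U,Z)+b(Y_t,U,Z)+b(Y,U_t,Z)+b(Y,U,\cC Z),\\
I_3&=a_t(U,Z)+a(\cC U,Z)+a(U,\cC Z),\\
I_4&=\E''(X)\big[X_t,X_{tt}-c''[q_t,q_t]e\big]+c''[q_t,q_{tt}]\langle\E'(X),e\rangle.
\end{align*}
Here $\cC Z=MZ+A\cS\tilde k$ and $(\cC U)_t=M_tU+MU_t+A_t\cS k+A\cS k_t$.

In $I_1$ we place $J_t$, $M$, $A_t$ and $M_t$ in $L^2$ and the two factors that accompany them in $L^4$. The two remaining terms are bounded by \eqref{k}. This gives
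$$|I_1|\lesssim d\Lambda z+(d\Lambda)^{1/2}z^{3/2}+\lambda\Lambda z.$$
In $I_2$ we use H\"older's inequality with exponents $(4,2,4)$, together with $\|\nabla\Phi_t\|_\infty\lesssim\Lambda$:
$$|I_2|\lesssim(d\Lambda)^{3/2}z^{1/2}+d\Lambda z+(d\Lambda)^{1/2}z^{3/2}+d^{3/2}(\lambda\Lambda)^{1/2}z.$$
The last term is $O(\lambda\Lambda z)$ by \eqref{L4}. From \eqref{C} we get $|I_3|\lesssim d\Lambda z$.

The stretching part of $\E''(X)[X_t,X_{tt}]$ pairs $X_{tts}$, which is $O(z)$ in $H^{-1/2}$, with a function that is $O(\Lambda)$ in $H^1$. The terms with $c''$ are $O(d^2\Lambda+dz)$. Hence
$$I_4=\frac12\frac d{dt}\|X_{tss}\|_2^2+O(d\Lambda z).$$

Let $H=2+m(Z,Z)+\|X_{tss}\|_2^2$. It is comparable to $\Lambda^2$, because $\|X_t\|_2\lesssim\Lambda^{1/4}$. Since $a(Z,Z)\geq cz^2-Cd^2\Lambda^2$, Young's inequality leads to
\begin{equation}\label{H}
H'+cz^2\leq Cd^2H\log H.
\end{equation}
At $t=0$ the fields $U$, $\cC U$ and $Y\in L^\infty$ do not depend on $n$. Taking $\phi=Z(0)$ in \eqref{ref} and using compatibility, we bound $H(0)$ uniformly in $n$. By \eqref{en} and \eqref{H}, the approximations are then bounded in
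\begin{equation}\label{class}
X\in W^{1,\infty}(0,T_0;H^2),\qquad U\in W^{1,\infty}(0,T_0;L^2)\cap H^1(0,T_0;H^1).
\end{equation}

\subsection{Higher regularity for $X$ and $u$}

Along a subsequence we have weak-$*$ convergence in \eqref{class}. In addition, $X_n\to X$ in $C([0,T_0];H^{\sigma})$ for $\sigma<2$, and $U_n\to U$ in $C([0,T_0];L^4_{loc})$. The test fields $P(q_n)\tilde v$ converge strongly in $H^1$, and their traces converge in $H^2$. So the limit attains the data and satisfies \eqref{kin} and \eqref{ref}.

By \eqref{ALE}, $\rho D_tu\in L^\infty(0,T_0;L^2+L^{4/3})$. Testing \eqref{ref} with $P(q)(g,0)$, we get
$$\Big|\int_\T X_{ss}\cdot\xi_{ss}\Big|\leq C\|\xi\|_{H^{1/2}}$$
for $\xi\in H^2\cap\ker\cA'(X)$. Adding multiples of $e$ extends this to all $\xi\in H^2$. Hence $X\in L^\infty(0,T_0;H^{7/2})$, and \eqref{weak} holds for all divergence-free $\phi\in H^1$ by density.

In each phase, $u$ now solves a steady Stokes system with source $-\rho D_tu$ and Dirichlet datum $X_t\in H^2$, in a uniformly $C^{2+\gamma}$ domain. We use the local interior and boundary $W^{2,p}$ estimates for this system \cite[Chapter IV]{GALDI}. With $p=4/3$ they show that $u$ is bounded, and then $D_tu\in L^\infty(0,T_0;L^2)$ by \eqref{ALE}. With $p=2$ they give $u\in L^\infty(0,T_0;H^2(\R^2\setminus\Gamma(t)))$.

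Finally, the last term of \eqref{ALE} is bounded in $H^1$ on each side of the circle and has zero traces, so it is bounded in $H^1(\R^2)$. Thus $D_tu\in L^2(0,T_0;H^1)$, and the solution is strong.

\subsection{Uniqueness}

It suffices to treat a short time interval, with $\bar X=X_0$. Reversing the last argument shows that any strong solution belongs to \eqref{class}. Consequently $v\in H^1(0,T;\cQ\times V)$. Constants may now depend on the two solutions $(q_i,v_i)$. Put $\hat q=q_1-q_2$ and
$$Z_i=P(q_i)(v_1-v_2),\qquad\delta=\|Z_1\|_2+\|\hat q\|_{H^2},\qquad z=\|Z_1\|_{H^1}.$$
Then $U_1-U_2=Z_1+B$, where $B=(P(q_1)-P(q_2))v_2$. The map $P$ is smooth on $H^2$ with values in the bounded operators, so
$$\|Z_1-Z_2\|_{H^1}\lesssim\delta z,\qquad\|B\|_{H^1}\lesssim\delta,\qquad\|Y_1-Y_2\|_{H^1}\lesssim z+\delta.$$
Up to an error $O(\delta\kappa)$ in $H^1$, where $\kappa=1+\|\partial_tv_2\|_{\cQ\times V}\in L^2(0,T)$, the derivative $B_t$ equals $P'(q_1)[\hat q_t]v_2$. By \eqref{ext} and \eqref{Kprime}, this term is $O(z)$ in $L^{4/3}+L^2$.

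Test the equation of the $i$-th solution with $Z_i$ and subtract. The elastic terms give $\frac12\frac d{dt}\|\hat q_{ss}\|_2^2+O(\delta z)$, and the viscous terms give $a(Z_1,Z_1)+O(\delta z)$. Using $\|Z_1\|_4\lesssim(\delta z)^{1/2}$ in the inertial terms, we arrive at
$$\frac{d}{dt}\Big(m(Z_1,Z_1)+\|\hat q_{ss}\|_2^2+\|\hat q\|_2^2\Big)+cz^2\lesssim(z+\delta\kappa)\big(\delta+(\delta z)^{1/2}\big).$$
The right side is at most $\eps z^2+C_\eps\kappa^2\delta^2$ for any $\eps>0$. Gr\"onwall's inequality gives $\delta=0$. \qed

\section{Absence of self-contact}

The following result uses no bound beyond the energy as $t$ approaches $T$.

\begin{thm}\label{nocontact}
Let $T<\infty$, and let $(u,X)$ be a strong solution on $[0,T']$ for all $T'<T$. Assume that $\inf_{\T\times[0,T)}|X_s|>0$. Then $X(t)$ converges in $C^1$, as $t\to T$, to an embedding $X(T)\in H^2$.
\end{thm}

Proof: In this section the constants are uniform in $t<T$, and the letters of Section 4 are free again. Set $d=1+\|u\|_{H^1}\in L^2(0,T)$. By Proposition \ref{basic}, $\|X_t\|_{H^{1/2}}\lesssim d$ and $X$ is bounded in $H^2$. So $X(t)$ converges in $C^1$ to an immersion $X(T)\in H^2$. Suppose that it is not injective.

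\subsection{Geometry near a contact point}

We may assume that the origin has $N\geq2$ preimages under $X(T)$. There are finitely many, because $X(T)$ is an immersion. The tangents at these points are parallel, since a transversal crossing would persist for $t<T$. We rotate so that they are horizontal, and write $(x,y)$ for the coordinates. Primes denote $x$-derivatives.

For $\ell$ small and $t$ close to $T$, the curve meets the square $(-\ell,\ell)^2$ in $N$ graphs $y=f_i(x,t)$ with $|f_i|<\ell/2$. We order them so that the gaps $h_i=f_{i+1}-f_i$ are positive for $t<T$. Note that $h_i(0,T)=0$.

On the $i$-th graph let $s_i(x,t)$ be the material label, $\sigma_i=|s_i'|$, and $v_i=u_1(x,f_i(x,t),t)$. By \eqref{kin},
\begin{equation}\label{graphs}
\partial_tf_i=(u_2-f_i'u_1)|_{y=f_i},\qquad\partial_t\sigma_i+(v_i\sigma_i)'=0,\qquad\partial_th_i+\Big(\int_{f_i}^{f_{i+1}}u_1\,dy\Big)'=0.
\end{equation}
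The vector $\Theta=(f_1',\dots,f_N',\sigma_1,\dots,\sigma_N)$ is continuous up to $t=T$, and the $\sigma_i$ are bounded below. From \eqref{graphs} and the trace theorem,
\begin{equation}\label{Theta}
\|\Theta\|_{H^1}\lesssim1,\qquad\|u|_{y=f_i}\|_{H^{1/2}}+\|\partial_tf_i\|_{H^{1/2}}+\|\Theta_t\|_{H^{-1/2}}\lesssim d.
\end{equation}
Let $\Theta^0=\Theta(0,T)=(0,\dots,0,\sigma_1^0,\dots,\sigma_N^0)$. After reducing $\ell$ and the time interval, we have $|\Theta-\Theta^0|\leq\eps$. The number $\eps$ is fixed in Section \ref{elastic} and depends only on $\Theta^0$.

We also write $n(x,t)=\|\partial_yu(x,\cdot,t)\|_{L^2(\R)}$, so that $\|n\|_2\leq d$. The oscillation of $u$ across the $i$-th gap, at fixed $x$, is at most $h_i^{1/2}n$.

Finally, for a positive $h\in H^2$ and a cutoff $\zeta$, an integration by parts gives
$$\int\zeta^4\frac{h'^4}{h^2}=\int\frac{\zeta^2h'^2}{h}\big(3\zeta^2h''+4\zeta\zeta'h'\big).$$
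By the Cauchy-Schwarz inequality we conclude that, on compact subintervals of $(-\ell,\ell)$,
\begin{equation}\label{bernis}
\|h_i'^2/h_i\|_2\lesssim1.
\end{equation}

\subsection{The contact set has measure zero}

Fix a gap, and write $h,\sigma,v$ for $h_i,\sigma_i,v_i$. The flux $\tilde q=\int_{f_i}^{f_{i+1}}(u_1-v)\,dy$ satisfies $|\tilde q|\leq h^{3/2}n$. By \eqref{graphs},
$$(\partial_t+v\partial_x)\log(h/\sigma)=-\tilde q'/h.$$
Given a point of $(-\ell,\ell)$, choose a smooth cutoff $\beta_0\geq0$ around its label at time $T$. For $t$ close to $T$, the function $\beta=\beta_0(s_i(x,t))$ is supported in a fixed compact subinterval, and it is transported by $v$. Using \eqref{bernis},
$$\Big|\frac d{dt}\int\beta\sigma\log\frac h\sigma\,dx\Big|=\Big|\int\tilde q\Big(\frac{(\beta\sigma)'}h-\frac{\beta\sigma h'}{h^2}\Big)dx\Big|\lesssim\int n\Big(|(\beta\sigma)'|+\beta\frac{|h'|}{h^{1/2}}\Big)dx\lesssim d.$$
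By Fatou's lemma, $\log h_i(\cdot,T)$ is locally integrable. Hence $h_i(\cdot,T)>0$ almost everywhere.

We can therefore pick $x_-<0<x_+$ at which all the gaps are open at time $T$. There is $\delta\in(0,\ell/2)$ such that $I=(x_--2\delta,x_++2\delta)$ is compactly contained in $(-\ell,\ell)$ and, for $t$ close to $T$,
\begin{equation}\label{open}
h_i\gtrsim1\quad\text{on }\bar I\setminus(x_-,x_+),\qquad1\leq i<N.
\end{equation}
Let $0\leq\zeta_0\leq1$ be smooth, equal to one on $[x_-,x_+]$ and supported in $(x_--\delta,x_++\delta)$. Put $\zeta=\zeta_0^2$ and $\chi=\zeta^2$, so that $|\chi'|+|\chi''|\lesssim\zeta$. We will estimate
$$Q=1+\sum_{i<N}\int_I\frac{dx}{h_i},\qquad G=1+\|\zeta\Theta''\|_2.$$
Both are finite for a.e. $t<T$. We have
\begin{equation}\label{sup}
\|\zeta\Theta'\|_\infty+\|\zeta|\Theta'|^2\|_2+\sup_I\frac{h_i'^2}{h_i}\lesssim G^{1/2}.
\end{equation}
The first two bounds follow from Agmon's inequality and \eqref{Theta}. For the third, use \eqref{open} outside $(x_-,x_+)$, and note that $h_i'^2/h_i=2h_i''$ at a positive interior maximum of this quotient.

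\subsection{The test field}

Define
$$\omega_i=\frac{\sigma_i\sigma_{i+1}}{\sigma_i^0\sigma_{i+1}^0},\qquad\alpha_i=\chi\frac{\omega_i\,h_i'}{(1+f_i'^2)^2},\qquad a_i=\chi f_1'+\sum_{k<i}\alpha_k,\qquad b_i=\chi\frac{\sigma_i'}{\sigma_i}.$$
The weight in $\alpha_i$ is chosen to produce the cancellation \eqref{cancel} below. Observe that
\begin{equation}\label{ai}
a_i=\chi f_i'+\chi F_i(\Theta),\qquad F_i(\Theta)=\sum_{k<i}\Big(\frac{\omega_k}{(1+f_k'^2)^2}-1\Big)h_k',\qquad\nabla F_i(\Theta^0)=0.
\end{equation}
By \eqref{Theta} and \eqref{sup},
\begin{equation}\label{data}
\begin{aligned}
\|a_i\|_{H^1}+\|b_i\|_2&\lesssim1,&\|a_i\|_{W^{1,\infty}}+\|b_i\|_\infty&\lesssim G^{1/2},\\
\|a_i\|_{H^2}+\|b_i\|_{H^1}&\lesssim G,&\qquad\|\partial_ta_i\|_{H^{-1/2}}+\|\partial_tb_i\|_{H^{-3/2}}&\lesssim d.
\end{aligned}
\end{equation}
Take the cutoff $\eta$ in the definition of $R$ supported in $(-\delta,\delta)$, and set
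$$\Psi_i(x,y)=(Ra_i+rRb_i)(x,r)\big|_{r=y-f_i(x,t)}.$$
From \eqref{ext} and \eqref{data} we obtain
\begin{equation}\label{Psi}
\|\Psi_i\|_{W^{1,4}}\lesssim1,\qquad\|\nabla\Psi_i\|_\infty\lesssim G^{1/2},\qquad\|\Psi_i\|_{H^2}\lesssim G,\qquad\|\partial_t\Psi_i\|_2\lesssim d.
\end{equation}
In the last bound, the term $\partial_tf_i\,\partial_y\Psi_i$ is estimated by placing both factors in $L^4$.

Let $S(\theta)=3\theta^2-2\theta^3$. We define $\Psi=\Psi_1$ below the first graph and $\Psi=\Psi_N$ above the last one. In the $i$-th gap $\Omega_i=\{x\in I,\ f_i<y<f_{i+1}\}$ we put
$$\Psi=\Psi_i+S(\theta)(\Psi_{i+1}-\Psi_i),\qquad\theta=\frac{y-f_i}{h_i}.$$
Since $S'(0)=S'(1)=0$, the pieces match to first order, with $\Psi=a_i$ and $\partial_y\Psi=b_i$ on the $i$-th graph. So $w=\nabla^\perp\Psi$ is a divergence-free $H^1$ field supported in the square, and we may use it in \eqref{weak}.

On compact time intervals before $T$ the gaps are bounded below, $\Theta\in L^\infty_tH^2$ and $\Theta_t\in L^\infty_tH^1$. Hence $w\in L^\infty_tH^1$ and $\Psi_t\in L^\infty_tH^1$ on such intervals, which justifies the computations that follow.

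We now isolate the singular part of $\nabla w$. In $\Omega_i$ we drop the index from $f_i,h_i,\alpha_i,\omega_i$, and write $\tau=(1,f')$, $\nu=(-f',1)$ and
$$\Psi=\Psi_i+\alpha S(\theta)+BS(\theta),\qquad B=(\Psi_{i+1}-a_{i+1})-(\Psi_i-a_i).$$
Each bracket vanishes on one side of the gap. Thus \eqref{Psi} and Poincar\'e's inequality in $y$ give
\begin{equation}\label{B}
\|B/h\|_{L^4(\Omega_i)}\lesssim1,\qquad|B|/h+|\nabla B|\lesssim G^{1/2},\qquad\|\nabla^2B\|_{L^2(\Omega_i)}\lesssim G.
\end{equation}
Direct differentiation shows that
$$\Big|\nabla\theta-\frac\nu h\Big|\leq\frac{|h'|}h,\qquad|\nabla^2\theta|\lesssim\frac{|\Theta'|}h+\frac{|h'|}{h^2}.$$
Since $|\alpha|\lesssim\chi|h'|$, these bounds and \eqref{sup} yield
\begin{align*}
\Big|\nabla^2(\alpha S(\theta))-\frac{\alpha S''(\theta)}{h^2}\,\nu\otimes\nu\Big|&\lesssim|\alpha''|+\frac{G^{1/2}}h,\\
|\nabla^2(BS(\theta))|&\lesssim|\nabla^2B|+G^{1/2}\Big(\frac1h+|\Theta'|\Big).
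\end{align*}
As $\iint_{\Omega_i}h^{-2}\leq Q$ and $\nu^\perp=-\tau$, we conclude that
\begin{equation}\label{split}
\nabla w=-\sum_{i<N}1_{\Omega_i}\frac{\alpha S''(\theta)}{h^2}\,\tau\otimes\nu+\mathcal R,\qquad\|\mathcal R\|_2\lesssim\varrho:=G+(GQ)^{1/2}.
\end{equation}
In the same way, \eqref{bernis}, \eqref{Psi} and \eqref{B} give $\|w\|_2\lesssim1$.

\subsection{The elastic term}\label{elastic}

On the $i$-th graph, $g=w\circ X$ equals $(-b_i,\,a_i'-f_i'b_i)$. There $X_s=\pm(1,f_i')/\sigma_i$ and $\partial_s=\pm\sigma_i^{-1}\partial_x$, so that
$$\sigma_i^2X_{ss}=\Big(-\frac{\sigma_i'}{\sigma_i},\ f_i''-f_i'\frac{\sigma_i'}{\sigma_i}\Big),\qquad g=\chi\sigma_i^2X_{ss}+(0,\ a_i'-\chi f_i'').$$
Let $c_0,C_0$ denote positive constants that depend only on $\Theta^0$. By \eqref{ai},
$$|g_s-\chi\sigma_i^2X_{sss}|\leq C_0\eps\chi|\Theta''|+C\zeta\big(1+|\Theta'|+\zeta|\Theta'|^2\big).$$
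The map $(f_i',\sigma_i)\mapsto X_s$ is a local diffeomorphism. Hence
$$c_0|\Theta''|^2-C_0|\Theta'|^4\leq\sum_i|X_{sss}(s_i(x))|^2\leq C_0\big(|\Theta''|^2+|\Theta'|^4\big).$$
Using \eqref{sup}, we find
$$\int_\T X_{sss}\cdot g_s\,ds\geq(c_0-C_0\eps)\|\zeta\Theta''\|_2^2-CG^{3/2}.$$
We fix $\eps$ so that $C_0\eps\leq c_0/2$. The stretching part of $\langle\E'(X),g\rangle$ is $O(\|g_s\|_2)=O(G)$. Therefore
\begin{equation}\label{el}
\langle\E'(X),w\circ X\rangle\leq-cG^2+CG^{3/2}.
\end{equation}

\subsection{The viscous term}

The viscosity has a constant value $\mu^{(i)}$ in $\Omega_i$. By \eqref{split},
$$2\int\mu\,\D u:\D w=\sum_{i<N}\mu^{(i)}V_i+O(d\varrho),\qquad V_i=-\iint_{\Omega_i}\frac{\alpha S''(\theta)}{h^2}\,2\tau\cdot(\D u)\nu.$$
We have $\nu=-f'\tau+(1+f'^2)(0,1)$, and incompressibility gives $\partial_yu_2=f'\partial_yu_1-\tau\cdot\nabla u_1$. It follows that
$$2\tau\cdot(\D u)\nu=(1+f'^2)^2\partial_yu_1+\Pi(f')\cdot(\tau\cdot\nabla)u$$
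for a polynomial vector $\Pi$. We split $V_i=V_{i1}+V_{i2}$ accordingly.

For the tangential part, let $\tilde u(x,\theta)=u(x,f+\theta h)$, so that $(\tau\cdot\nabla)u=\partial_x\tilde u-\theta h'\partial_yu$. Since $\int_0^1S''=0$, the function $m=\int_0^1S''\tilde u\,d\theta$ satisfies $|m|\lesssim h^{1/2}n$. We integrate by parts in $x$ and use \eqref{sup}:
$$|V_{i2}|\lesssim\int_I\Big|\Big(\frac{\alpha\Pi(f')}h\Big)'\Big||m|+\int_I\frac{|\alpha h'|}{h^2}h^{1/2}n\lesssim G^{1/2}\int_I\frac n{h^{1/2}}\lesssim d\varrho.$$

For the main part, set $\bar v=(v_i+v_{i+1})/2$ and $q=\int_f^{f+h}(u_1-\bar v)\,dy$. Then $|q|\leq h^{3/2}n$, and $h_t+(\bar vh+q)'=0$ by \eqref{graphs}. Since $S''=6-12\theta$, we have
$$\int_f^{f+h}S''(\theta)\,\partial_yu_1\,dy=\frac{12q}h.$$
Therefore
\begin{align*}
V_{i1}&=-12\int\chi\omega\frac{h'q}{h^3}=-6\int\frac{(\chi\omega q)'}{h^2}=6\int\chi\omega\frac{h_t+(\bar vh)'}{h^2}+O(d\varrho)\\
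&=-6\frac d{dt}\int\frac{\chi\omega}h+6\int\frac\chi h\big(\omega_t+\bar v\omega'+2\bar v'\omega\big)+6\int\frac{\chi'\omega\bar v}h+O(d\varrho).
\end{align*}
The integral with $\chi'$ is $O(d)$ by \eqref{open}. In the middle integral, the energy does not control $\bar v'/h$. However, the equations for $\sigma_i$ and $\sigma_{i+1}$ in \eqref{graphs} remove that term:
\begin{equation}\label{cancel}
\omega_t+\bar v\omega'+2\bar v'\omega=\frac\omega2(v_{i+1}-v_i)\Big(\frac{\sigma_i'}{\sigma_i}-\frac{\sigma_{i+1}'}{\sigma_{i+1}}\Big).
\end{equation}
Only the sliding velocity remains, and $|v_{i+1}-v_i|\leq h^{1/2}n$. By \eqref{sup} this integral is also $O(d\varrho)$. We have shown that
\begin{equation}\label{visc}
2\int\mu\,\D u:\D w=-6\frac d{dt}\sum_{i<N}\mu^{(i)}\int\frac{\chi\omega_i}{h_i}\,dx+O(d\varrho).
\end{equation}

\subsection{The inertial term and the final estimate}

Since $D_t\rho=0$, we can move the material derivative to the test field:
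$$\int\rho D_tu\cdot w=\frac d{dt}\int\rho u\cdot w-\int\rho u\cdot(u\cdot\nabla w)-\int\rho u\cdot\nabla^\perp\Psi_t=:\frac d{dt}\int\rho u\cdot w-L_1-L_2.$$

The part $\mathcal R$ of \eqref{split} contributes $O(\|u\|_4^2\varrho)=O(d\varrho)$ to $L_1$. In $\Omega_i$ we have $|u|^2\lesssim|u(x,f)|^2+hn^2$. So by \eqref{Theta} and \eqref{bernis} the singular part contributes at most a constant times
$$\int_I|u(x,f)|^2\frac{|h'|}h+\int_In^2\lesssim\|u(\cdot,f)\|_8^2\,\|h'h^{-1/2}\|_4\,Q^{1/2}+d^2\lesssim d^2Q^{1/2}.$$

In $L_2$ we integrate by parts in each phase. On the $i$-th graph $\Psi_t=\partial_ta_i-b_i\partial_tf_i$, so
$$|L_2|\lesssim d\|\Psi_t\|_2+\sum_i\Big|\int_I\big(u|_{y=f_i}\cdot(1,f_i')\big)\big(\partial_ta_i-b_i\partial_tf_i\big)\,dx\Big|.$$
The sum is $O(d^2)$ by \eqref{Theta} and \eqref{data}. The function $\Psi_t$ consists of bounded multiples of the $\partial_t\Psi_i$, which are controlled by \eqref{Psi}, and of $S'(\theta)\theta_t(\alpha+B)$ in each gap. Since $|\theta_t|\leq(|\partial_tf_i|+|\partial_tf_{i+1}|)/h$, the $L^2$ norm of this last term is at most a constant times
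$$\big(\|\partial_tf_i\|_4+\|\partial_tf_{i+1}\|_4\big)\big(\|h'h^{-1/2}\|_{L^4(I)}+\|B/h\|_{L^4(\Omega_i)}\big)\lesssim d.$$
Altogether,
\begin{equation}\label{inertia}
\int\rho D_tu\cdot w=\frac d{dt}\int\rho u\cdot w+O(d\varrho+d^2Q^{1/2}).
\end{equation}

Now define
$$\mathcal H=C_1+6\sum_{i<N}\mu^{(i)}\int\frac{\chi\omega_i}{h_i}\,dx-\int\rho u\cdot w.$$
By \eqref{open} and $\|u\|_2\|w\|_2\lesssim1$, it is comparable to $Q$ when $C_1$ is large. Inserting \eqref{el}, \eqref{visc} and \eqref{inertia} in \eqref{weak}, we obtain
$$\mathcal H'+cG^2\lesssim G^{3/2}+dG+d(GQ)^{1/2}+d^2Q^{1/2}.$$
Young's inequality gives $\mathcal H'\lesssim d^2\mathcal H$. As $d\in L^2(0,T)$, the quantity $Q$ stays bounded up to time $T$.

By Fatou's lemma, $1/h_1(\cdot,T)$ is integrable on $I$. But $h_1(\cdot,T)$ is Lipschitz and vanishes at $0$. This contradiction shows that $X(T)$ is injective. \qed

\section{Global regularity}

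We can now state the main result.

\begin{thm}\label{main}
Assume that $\rho_1,\rho_2,\mu_1,\mu_2>0$, and that $W\geq0$ is smooth on $(0,\infty)$ and satisfies \eqref{barrier}. For any compatible data $(u_0,X_0)$, the system \eqref{kin}-\eqref{force} has a unique global strong solution. In particular, $\Gamma(t)$ never touches itself, and
\begin{gather*}
X\in C([0,T];C^{2+\gamma})\cap L^\infty(0,T;H^{7/2}),\qquad u\in L^\infty(0,T;H^2(\R^2\setminus\Gamma(t))),\\
D_tu\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1),
\end{gather*}
for all $T>0$ and $\gamma\in(0,1)$. If \eqref{barrier} is not assumed, there is a unique maximal strong solution, and its lifespan $T^*$ can be finite only if $\inf_{\T\times[0,T^*)}|X_s|=0$.
\end{thm}

Proof: Theorem \ref{local} with $\bar X=X_0$ gives a unique strong solution on a maximal interval $[0,T^*)$. Suppose that $T^*<\infty$ and that $|X_s|$ is bounded below. By Theorem \ref{nocontact}, $X(t)$ converges in $C^1$ to an embedding $\bar X\in H^2$, which encloses the same area.

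Let $r_0,T_0$ be given by Theorem \ref{local} for this $\bar X$ and for $E_0=E(0)+1$. Choose $t_0\in(T^*-T_0,T^*)$ such that $(u(t_0),X(t_0))$ is compatible and $\|X(t_0)-\bar X\|_{C^1}<r_0$. The solution that starts from these data lives on $[t_0,t_0+T_0]$, and it agrees with $(u,X)$ before $T^*$. This contradicts maximality, and proves the last assertion.

Under \eqref{barrier}, Proposition \ref{basic}(iii) bounds $|X_s|$ from below. Hence $T^*=\infty$. \qed

\begin{rem}
The proof applies equally to finitely many membranes that enclose disjoint domains, each with its own density and viscosity. Section 4 then uses one reference circle and one area constraint for each membrane. Section 5 is local and does not ask which membrane a graph belongs to. So different membranes never collide either.
\end{rem}

\end{document}
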